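\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title{The largest acylindrical action of $\mathrm{Out}(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mc}{Mc}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\dep}{dp}
\newcommand{\CZ}{\mathcal Z_n}
\newcommand{\ft}{\mathfrak t}

\begin{document}

\begin{abstract}
We prove that for $n\ge 3$ the group $\Out(F_n)$ acts acylindrically on the maximally cyclic splitting graph, and that this action dominates every acylindrical action of $\Out(F_n)$ on a hyperbolic space. Thus $\Out(F_n)$ has a largest, and universal, acylindrical action. We also deduce the conjecture of Gupta and Wigglesworth that every loxodromic element for the cyclic splitting complex is WPD.
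\end{abstract}

\maketitle

\section{Introduction}

An isometric action of a group $G$ is \emph{acylindrical} if for every $r$ there are $R$ and $p$ such that, whenever $d(x,y)\ge R$, fewer than $p$ elements of $G$ move both $x$ and $y$ by at most $r$. The model example is the action of a mapping class group on the curve complex. This complex is hyperbolic by a theorem of Masur and Minsky~\cite{MM}, and the action is acylindrical by a theorem of Bowditch~\cite{Bow}.

A group usually has many acylindrical actions on hyperbolic spaces, and one would like to single out a best one. An element is a \emph{generalized loxodromic} if it is loxodromic in at least one such action. An acylindrical action on a hyperbolic space is \emph{universal} if it makes all generalized loxodromics loxodromic at once. Osin~\cite{Os} asked whether every finitely generated group has a universal action, and Abbott~\cite{Ab} showed that the answer is no. Abbott, Balasubramanya and Osin~\cite{ABO} ordered the cobounded acylindrical actions by coarsely Lipschitz domination of orbits, and found finitely presented groups with no \emph{largest} action. On the positive side, Abbott, Behrstock and Durham~\cite{ABD} constructed largest and universal actions for hierarchically hyperbolic groups. Their theorem does not cover $\Out(F_n)$ with $n\ge3$, and for this group both existence questions have remained open.

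There are three standard candidates. Bestvina and Feighn~\cite{BF14} proved that the free factor complex is hyperbolic and that its loxodromics, the fully irreducible elements, satisfy WPD. This is a weak form of acylindricity which concerns one axis at a time. Handel and Mosher~\cite{HM13} proved that the free splitting complex is hyperbolic. It has more loxodromics, but some of them fail WPD~\cite{HM19}. Between the two lies the \emph{cyclic splitting complex} $FZ_n$, together with its variant $\CZ=FZ_n^{\max}$ in which nontrivial edge groups must be maximal cyclic. Mann~\cite{Man} and Horbez~\cite{Hor} proved that these graphs are hyperbolic, by the method that Kapovich and Rafi~\cite{KR} had introduced to pass from free splittings to free factors.

Gupta and Wigglesworth~\cite{GW} showed that the loxodromics for $\CZ$ are the elements with a \emph{$\mathcal Z^{\max}$--filling lamination}. This is an attracting lamination whose generic leaves are not carried by a vertex group of any splitting in $\CZ$. They proved the analogous statement for $FZ_n$, showed that the loxodromics for $FZ_n$ have virtually cyclic centralizers, and conjectured that they satisfy WPD.

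Our main result is the following.

\begin{thm}\label{thm:A}
Let $n\ge 3$.
\begin{enumerate}
\item The action of $\Out(F_n)$ on $\CZ$ is acylindrical.
\item Suppose that $\Out(F_n)$ acts acylindrically on a hyperbolic geodesic space $Z$, and let $z\in Z$ and $y\in\CZ$. Then there is $C$ such that $d_Z(z,\phi z)\le C\,d(y,\phi y)+C$ for all $\phi\in\Out(F_n)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:B}
Let $n\ge3$.
\begin{enumerate}
\item The action on $\CZ$ is the largest acylindrical action of $\Out(F_n)$, and it is universal. The generalized loxodromics of $\Out(F_n)$ are exactly the elements with a $\mathcal Z^{\max}$--filling lamination.
\item Every element of $\Out(F_n)$ that is loxodromic on $FZ_n$ satisfies WPD.
\end{enumerate}
\end{cor}

The proof starts from the following observation: if a piece of structure is carried unchanged through a sequence of Stallings folds, then that sequence has bounded image in a suitable graph. In a similar argument in~\cite{KR} the piece is a loop labelled by a basis element. In Lemma~\ref{lem:carry} it is a cyclic splitting, built by blowing up vertices. It follows that folding over a large distance in $\CZ$ produces words with a long hierarchy of repeated subwords. We call the length of this hierarchy the \emph{depth} of the word. Automorphisms that move the base point of $\CZ$ a bounded distance change depth by a bounded amount.

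We then consider \emph{forks}, which are places where two deep words diverge. Up to a shallow initial error, only boundedly many rays issue from forks (Proposition~\ref{prop:forks}). So among many automorphisms that almost fix a long geodesic, a definite proportion have the same effect on one such ray. The positions at which the ray repeats its own beginning then put these automorphisms in a linear order. A general criterion (Proposition~\ref{prop:crit}) derives acylindricity from this order and a lower bound on translation lengths.

Several steps have precedents. Propositions~\ref{prop:fill} and~\ref{prop:gap} are versions for $\CZ$ of the Strong Two Over All Theorem and the translation length bound that Handel and Mosher~\cite{HM22,HM25} proved for free splitting complexes. Lemma~\ref{lem:surv} plays the role of the nesting lemma of~\cite{MM}. Greedy folding and the pulling back of illegal turns come from~\cite{GL07,BF14}. Proposition~\ref{prop:forks} is a finite analog of the index bound for laminations~\cite{CH}. Our use of it resembles the use of asymptotic orbits to study automorphisms of subshifts~\cite{DDMP}.

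\section{An acylindricity criterion for hyperbolic graphs}

\begin{conv}
Edges of graphs have length $1$. We write $(x|w)_y$ for the Gromov product and $\tau(\psi)$ for the stable translation length of an isometry. Recall that if a group acts with bounded orbits on a $\delta$--hyperbolic geodesic space, then some orbit has diameter at most $c_1=c_1(\delta)$.
\end{conv}

\begin{defn}[Monotone elements]
Let $G$ act on a hyperbolic graph. For vertices $x,y$ and $c\ge0$ put
\[
U(x,y,c)=\{g\in G : (x|gy)_y\le c\}.
\]
Let $L$ be a function from $G$ to a well-ordered set. An element $\psi$ is \emph{increasing} on $U\subseteq G$ if $L(\psi g)>L(g)$ for all $g\in U$. It is \emph{decreasing} if $L(\psi g)<L(g)$ for all $g\in U$. In either case it is \emph{monotone}.
\end{defn}

\begin{prop}\label{prop:crit}
Let a torsion-free group $G$ act on a $\delta$--hyperbolic graph. Suppose that there are $\epsilon>0$ and an integer $\omega\ge1$ with the following properties.
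\begin{enumerate}
\item Every $\psi\in G$ has bounded orbits or satisfies $\tau(\psi)\ge\epsilon$.
\item For all $p,q,r,c$ there is $R$ such that the following holds. Let $d(x,y)\ge R$, and let $\phi_1,\dots,\phi_p\in G$ move $x$ and $y$ by at most $r$. Then there are a set $I$ of at least $p/\omega$ indices and a function $L$ such that every nontrivial product of at most $q$ elements $\phi_i^{-1}\phi_j$, with $i,j\in I$, is monotone on $U(x,y,c)$.
\end{enumerate}
Then the action is acylindrical.
\end{prop}

\begin{proof}
We first show that if $\phi\ne1$ moves two vertices by at most $r$, and these vertices are far enough apart in terms of $r$, then $\tau(\phi)\ge\epsilon$. Otherwise some orbit $\langle\phi\rangle z$ has diameter at most $c_1$. One of the two vertices, say $x$, is far from $z$. Apply (2) to $x,z$ and $\phi,\dots,\phi^{\omega+1}$. We find a nontrivial power $\psi$ of $\phi$ that is monotone on $U(x,z,c_1)\supseteq\langle\phi\rangle$. Then one of the sequences $L(\psi^k)$, $L(\psi^{-k})$ decreases forever, which is impossible.

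We use the following standard fact, in which $C\ge\delta+1$ depends only on $\delta$. If $d(x,y)$ is large compared with $r'$, then an isometry $\psi$ moving $x$ and $y$ by at most $r'$ shifts the middle third of $[x,y]$ towards $y$ by some amount $\beta(\psi)\in[-r',r']$, up to an error $C$. We have $\beta(1)=0$ and, whenever the terms are defined,
\[
|\beta(\psi\psi')-\beta(\psi)-\beta(\psi')|\le C,\qquad |\beta(\psi)|\ge\tau(\psi)-C .
\]

Fix $r$. Choose integers $k\ge2$ and $l$ with $k\epsilon\ge100C$ and $98Cl>2r+2C$. Put $M=kl$, $p=\omega(M+1)$ and $q=2M^2$. Suppose that $p$ distinct elements $\phi_i$ move $x$ and $y$ by at most $r$, where $d(x,y)$ is very large. We will apply $\beta$ only to words of bounded length in the $\phi_i$. These move $x$ and $y$ by at most some $r'$ depending only on $r$.

Let $\psi\ne1$ be a product of at most $q$ elements $\phi_i^{-1}\phi_j$. By the first paragraph $|\beta(\psi^k)|\ge99C$. Call $\psi$ \emph{positive} if $\beta(\psi^k)>0$. Exactly one of $\psi^{\pm1}$ is positive. Conjugating by another such product changes $\beta(\psi^k)$ by at most $3C$, and so preserves positivity. If $\psi$ is positive, then $x$ and $y$ lie, in this order, within bounded distance of an oriented quasi-axis of $\psi^k$. Hence there is $c=c(r')\ge r'$ such that $U=U(x,y,c)$ contains all positive powers of $\psi$.

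Take $I$ and $L$ from (2), and from now on use only indices in $I$. A positive element cannot be decreasing on $U$, so it is increasing. It follows that $\psi$ is positive if and only if $L(\psi)>L(1)$. If $\psi$ and $\psi'$ are positive, then $L(\psi\psi')>L(\psi')>L(1)$. So products of positive elements are positive, as long as they have length at most $q$.

We finish as in H\"older's theorem on ordered groups. Number $M+1$ of the elements as $\phi_0,\dots,\phi_M$ so that each $a_i=\phi_{i-1}^{-1}\phi_i$ is positive. Choose $a$ among the $a_i$ so that each $a^{-1}a_i$ is positive or trivial. Then
\[
u=a^{-M}\phi_0^{-1}\phi_M=\prod_{i=1}^M a^{-(M-i)}(a^{-1}a_i)\,a^{M-i}
\]
is positive or trivial. Since $\beta(u^k)\le k(\beta(u)+C)$, we get $\beta(u)\ge-C$. Also $\beta(a^M)\ge98Cl$. Thus $2r\ge\beta(\phi_0^{-1}\phi_M)\ge98Cl-2C$, a contradiction.
\end{proof}

\section{The cyclic splitting graph and Stallings folds}

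\begin{conv}
We fix $n\ge3$ and write $F=F_n$. All constants may depend on $n$. A \emph{splitting} is a simplicial tree, not a point, with a minimal action of $F$ without inversions, whose edge stabilizers are trivial or maximal cyclic. It is a \emph{free splitting} if the edge stabilizers are trivial, and a \emph{free tree} if the action is free. Translation length in $T$ is denoted $\ell_T$, and $\Out(F)$ acts so that $\ell_{\phi T}(\phi(g))=\ell_T(g)$.

A \emph{natural vertex} is one of valence at least $3$. The natural vertices cut the tree into \emph{natural edges}. A free splitting has fewer than $3n$ orbits of each. A \emph{copy} of a segment is an $F$--translate of it.
\end{conv}

\begin{defn}[Maximally cyclic splitting graph]
The vertices of $\CZ$ are the splittings with one orbit of edges, up to equivariant isomorphism. Two vertices are adjacent if they are \emph{compatible}, that is, if they have a common refinement. Allowing all cyclic edge groups gives $FZ_n$. For arbitrary splittings $S,T$ we let $d(S,T)$ be the largest distance in $\CZ$ between a one-edge collapse of $S$ and a one-edge collapse of $T$.
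\end{defn}

\begin{defn}[Foldable maps]
Let $f\colon S\to T$ be an equivariant map of free splittings which, after subdivision, sends edges to edges. Two directions at a vertex lie in the same \emph{gate} if they have the same image, and they then form an \emph{illegal turn}. A segment or line with no illegal turn is \emph{legal}, and $f$ embeds it in $T$. The map $f$ is \emph{foldable} if every vertex has at least two gates.
\end{defn}

A foldable map factors into Stallings folds $S=S_0\to\dots\to S_m=T$. The maps $S_i\to S_j$ are foldable, and $d(S_i,S_{i+1})\le c_0$ for a constant $c_0$; see~\cite[Section 2]{HM13}. So if $d(S,T)$ is large, we can factor $f$ into many foldable maps between trees that are far apart.

\begin{thm}[\cite{HM13,Man,Hor}]\label{thm:hyp}\
\begin{enumerate}
\item The graphs $\CZ$ and $FZ_n$ are hyperbolic. In each of them, the fold sequences of foldable maps are uniformly Hausdorff-close to geodesics.
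\item Every vertex $x$ of $\CZ$ is compatible with a free splitting, and is within distance $2$ of the Cayley tree of a basis. For every free tree $T$ there is a foldable map $X\to T$ with $d(x,X)\le2$.
\end{enumerate}
\end{thm}

Part (1) is obtained from the free splitting complex by the criterion of~\cite{KR}.

For a subset $\mathcal C\subseteq F$, the \emph{McCool group} $\Mc(\mathcal C)\le\Out(F)$ consists of the elements that fix the conjugacy class of every member of $\mathcal C$.

\begin{thm}\label{thm:mc}\
\begin{enumerate}
\item The group $\Mc(\mathcal C)$ is infinite if and only if there is a splitting in which every element of $\mathcal C$ is elliptic.
\item There is $B$ such that every strictly decreasing chain of McCool groups has at most $B$ terms.
\end{enumerate}
\end{thm}

In (1), a splitting gives infinitely many twists. The converse is Paulin's limiting argument followed by Rips theory; see~\cite{BF95} and~\cite[Section 7]{GLa}. The set $\mathcal C$ may be infinite because the point stabilizers of the limit tree are finitely generated and fall into finitely many conjugacy classes~\cite{GaL}. Part (2) is the uniform chain condition of Guirardel and Levitt~\cite{GLb}.

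\section{The depth of a segment}

For a segment $\sigma$ in a free splitting $S$, let $\sigma^\circ$ be the union of the natural edges contained in $\sigma$. A subgroup of $F$ is \emph{filling} if it fixes no vertex of any splitting.

\begin{defn}[Survival and depth]
A segment $\sigma\subset S$ \emph{survives} in a splitting $T$ if $\sigma^\circ\neq\emptyset$ and there is an edge $e$ of $T$ with the following property. Every element of $F$ whose axis in $S$ contains $\sigma^\circ$ is hyperbolic in $T$, and its axis there contains $e$.

We write $\sigma\prec\sigma'$ if $\sigma^\circ\ne\emptyset$ and there is a finite set $H\subset F$ such that the copies $h\sigma^\circ$, $h\in H$, lie in $\sigma'$, have disjoint interiors, and $\langle H^{-1}H\rangle$ is filling and not cyclic. We call these copies a \emph{filling family}. The \emph{depth} $\dep\sigma$ is the largest $k$ for which there is a chain $\sigma_0\prec\dots\prec\sigma_k\subseteq\sigma$ with $\sigma_0^\circ\ne\emptyset$. It is $-1$ if $\sigma^\circ=\emptyset$.
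\end{defn}

Survival and depth are $F$--invariant and monotone under inclusion. A filling family has at least three members, and at most one of them has a given point in its interior. Hence for a concatenation
\begin{equation}\label{eq:sub}
\dep(\sigma\sigma')\le\max(\dep\sigma,\dep\sigma')+1 .
\end{equation}
In particular, the prefixes of $\sigma$ attain every depth up to $\dep\sigma$.

\begin{rem}\label{rem:prec}
(1) Suppose that $\sigma\prec\sigma'$ and that $\sigma'$ is legal for a foldable map $f$. Then $z\prec f(\sigma')$ for every segment $z\subseteq f(\sigma^\circ)$ with $z^\circ\neq\emptyset$.

(2) Let $E$ be a natural edge and let $H$ consist of \emph{all} $h$ with $hE\subseteq\sigma'$. If $\langle H^{-1}H\rangle$ is filling, then it is not cyclic, so $E\prec\sigma'$. Indeed, two consecutive copies of $E$ give a nontrivial element of translation length at most $1$ in the one-edge collapse defined by $E$. That element is elliptic or primitive, so any cyclic group containing it lies in a proper free factor.
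\end{rem}

\begin{lem}\label{lem:surv}
Let $\sigma,\sigma'$ be segments in a free splitting $S$.
\begin{enumerate}
\item If $\sigma\prec\sigma'$ and $\sigma$ survives in a vertex $T$ of $\CZ$, then $\sigma'$ survives in $T$ and in every adjacent vertex $T'$.
\item If $\dep\sigma\ge d(S,T)$, then $\sigma$ survives in every one-edge collapse of $T$.
\item If $\sigma$ survives in a one-edge free splitting $T$, then the copies of $\sigma$ in the axis of an element $g$ form at most $\ell_T(g)$ orbits under $\langle g\rangle$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e$ be the edge of $T$ given by survival. For (1), lift $e$ to a common refinement of $T$ and $T'$. If the axis of $g$ in $S$ contains $(\sigma')^\circ$, then its axis in the refinement contains all the edges $he$, $h\in H$, and so contains their convex hull. If this hull contains an edge of $T'$, we are done. Otherwise it collapses to a vertex of $T'$. Then $H^{-1}H$ fixes the image of $e$ in $T'$, contrary to filling.

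A natural edge survives in the one-edge collapse it defines, so (2) follows from (1) by induction. For (3), a copy $h\sigma$ in the axis of $g$ gives the edge $he$ on its axis in $T$, and distinct copies give distinct edges.
\end{proof}

The next lemma resembles an argument of Kapovich and Rafi. Its first part is well known; compare~\cite{BFsub}.

\begin{lem}\label{lem:carry}
For every $m$ there is $\Delta_0$ with the following property. Let $f\colon S\to T$ be foldable with $d(S,T)\ge\Delta_0$. Let $J$ be a nondegenerate subsegment of a natural edge of $T$ whose interior contains no image of a natural vertex of $S$. For a natural edge $E$ of $S$ put $H_E=\{h: hJ\subseteq f(E)\}$. Then:
\begin{enumerate}
\item Some $H_E$ has at least $m$ elements.
\item The subgroup $K$ generated by all the sets $H_E^{-1}H_E$ is filling.
\end{enumerate}
\end{lem}

\begin{proof}
Factor $f$ into folds $S_i\to S_{i+1}$, and choose a point $p$ in the interior of $J$ that is not a vertex. Let $P_i\subset S_i$ be the preimage of $Fp$. Let $A_i$ be the dual tree, whose vertices are the components of $S_i-P_i$ and whose edges are the points of $P_i$. Then $A_i$ is a collapse of $S_i$, and there are simplicial maps $A_i\to A_j$ for $i\le j$. Note that $hp\in f(E)$ if and only if $h\in H_E$.

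If (1) fails, then $P_0$ has at most $3nm$ orbits. The number of orbits of $P_i$ does not increase with $i$. While it is constant, the maps $A_i\to A_j$ are injective on edges, and so are isomorphisms. This bounds $d(S,T)$ in terms of $m$.

Suppose that $K$ fixes a vertex $v_0$ of a splitting $V$. Colour each edge of $A_i$ lying over $hp$ by the vertex $hv_0$. For a vertex $v$ of $A_i$, let $V_v\subseteq V$ be the convex hull of the colours of the edges at $v$. Replace each $v$ by a copy of $V_v$, attaching each edge at its colour. Then collapse the edges of $A_i$, and call the resulting tree $W_i$.

The tree $W_i$ maps equivariantly to $V$, so it has a nontrivial minimal subtree $W_i'$. Its edges are pairs $(v,e)$ with $e$ an edge of $V_v$. The stabilizer of such a pair is the intersection of a free factor with $\Stab(e)$, so it is trivial or maximal cyclic. Thus $W_i'$ is a splitting, and it is compatible with $A_i$. The maps $A_i\to A_j$ preserve colours, so they induce maps $W_i\to W_j$ that send edges to edges and preserve the second coordinate.

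Let $\Sigma_0$ be the set of vertices of $A_0$ that contain a natural vertex of $S$, and let $\Sigma_i$ be its image in $A_i$. Since $K$ fixes $v_0$, the colour is constant along each natural edge of $S$. So all edges of $W_0$ lie over $\Sigma_0$. The image of $W_0$ contains $W_i'$, so all edges of $W'_i$ lie over $\Sigma_i$. If $\Sigma_i\to\Sigma_j$ is injective, then $W_i'\to W_j$ is injective on edges, and so is an isomorphism onto $W_j'$. In that case $d(S_i,S_j)\le4$.

Finally, the stabilizers of points of $\Sigma_i$ are free factors. Consider the sum of $n+1-\operatorname{rank}\Stab(v)$ over the orbits of $\Sigma_i$. It is at most $3n(n+1)$, it never increases, and it drops whenever $\Sigma_i\to\Sigma_{i+1}$ is not injective. So $d(S,T)$ is again bounded.
\end{proof}

\begin{prop}\label{prop:fill}
There is $\Delta$ such that, if $f\colon S\to T$ is foldable and $d(S,T)\ge\Delta$, then for every natural edge $E$ of $T$ there is a natural edge $E'$ of $S$ with $E\prec f(E')$.
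\end{prop}

\begin{proof}
Let $K(f,E)$ be generated by the elements $h^{-1}h'$ such that $hE$ and $h'E$ lie in the image of one natural edge of $S$. We claim that $K(f,E)$ is filling when $d(S,T)$ is large. Factor $f$ as $S\to S'\to T$ with both distances large. By Lemma~\ref{lem:carry}(1), applied to a small subsegment of $E$, some natural edge of $S'$ contains $3n$ non-overlapping segments that map onto copies of $E$. One of these has no image of a natural vertex of $S$ in its interior. Lemma~\ref{lem:carry}(2) for this segment proves the claim.

It follows that for any two natural edges $E_1,E_2$ of $T$ in distinct orbits, the image of some natural edge of $S$ contains copies of both. Otherwise $K(f,E_1)$ would fix a vertex of the one-edge collapse defined by $E_2$. Apply this repeatedly along a factorization of $f$, each time replacing two edges by one that covers both. We conclude that, when $d(S,T)$ is large, the image of a single natural edge contains a copy of every natural edge of $T$.

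Now factor $f$ as $S\to S'\xrightarrow{f'}T$ with both distances large, and choose $E'$ whose image contains a copy of every natural edge of $S'$. For $H=\{h:hE\subseteq f(E')\}$, the group $\langle H^{-1}H\rangle$ contains $K(f',E)$. Apply Remark~\ref{rem:prec}(2).
\end{proof}

\begin{cor}\label{cor:deep}
Let $f\colon S\to T$ be foldable.
\begin{enumerate}
\item For every $k$ there is $\Lambda(k)$ such that, if $d(S,T)\ge\Lambda(k)$, the image of some natural edge of $S$ has depth at least $k$.
\item For all $k,r$ there is $R$ such that, if $d(S,T)\ge R$, then $T$ contains a segment of depth at least $k$ that survives in no vertex $V$ with $d(S,V)\le r$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Proposition~\ref{prop:fill} $k$ times and use Remark~\ref{rem:prec}(1).

For (2), go backwards along a fold sequence and choose trees $T=T_0,T_1,\dots,T_m$ so that $d(S,T_j)$ drops by between $\Delta$ and $\Delta+c_0$ at each step, and $d(S,T_m)\le\Delta+1$. Choose natural edges $E_j\subset T_j$ so that the image of $E_{j+1}$ contains a filling family of copies of $E_j$. Their images in $T$ form a chain $w_0\prec\dots\prec w_m$.

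The image of $E_m$ contains two equally oriented copies $E$ and $gE$ of $E_{m-1}$. The axis of $g$ in $T_{m-1}$ is legal. Let $V_0$ be the one-edge collapse defined by $E$. Then $\ell_{V_0}(g)>0$, and the axis of $g$ in $T$ contains at least $3\ell_{V_0}(g)$ orbits of copies of $w_{m-2}$. By Lemma~\ref{lem:surv}(3), $w_{m-2}$ does not survive in $V_0$. Since $d(S,V_0)$ is bounded, Lemma~\ref{lem:surv}(1) gives a constant $C$ such that $w_j$ survives in no $V$ with $d(S,V)\le r$ when $j\le m-r-C$. For large $R$ we may take $j=k$.
\end{proof}

\begin{prop}\label{prop:gap}
There is $\epsilon>0$ such that every $\phi\in\Out(F)$ with unbounded orbits in $\CZ$ has $\tau(\phi)\ge\epsilon$.
\end{prop}

\begin{proof}
The element $\phi$ is irreducible relative to a maximal proper invariant free factor system, possibly empty. So it has an irreducible train track representative. This consists of a free splitting $S$, a lift $\Phi\in\Aut(F)$, and a map $f\colon S\to S$ with $f(gx)=\Phi(g)f(x)$. The map preserves vertices, has irreducible transition matrix, and all its iterates embed each edge. We may assume that all vertices of $S$ are natural, because valence-two homotopies do not increase the Perron--Frobenius eigenvalue, and a representative with least eigenvalue is a train track map. See~\cite[Section 1]{BH}, and~\cite{CT,Ly} for nontrivial vertex groups.

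The eigenvalue exceeds $1$, since otherwise $\phi$ fixes $S$. Each $f^i$ is then a foldable map $\phi^iS\to S$. The matrix has fewer than $3n$ rows, so there are a bounded $m$ and an edge $e$ such that $f^m(e)$ contains three copies of $e$. Put $g=f^m$ and $\Psi=\Phi^m$. Let $b_1e$ and $b_2e$ be equally oriented copies in $g(e)$, and put $h=b_2b_1^{-1}$. All iterates of $f$ embed the axis of $h$.

No splitting $V$ makes all the elements $\Psi^j(h)$, $j\ge0$, elliptic. Indeed, by Corollary~\ref{cor:deep}(1), some $f^i(E)$ has depth at least $d(S,V)$, and so do its later iterates. By irreducibility, the axis of $\Psi^j(h)$ contains a copy of one of these for large $j$. By Lemma~\ref{lem:surv}(2), $\Psi^j(h)$ is hyperbolic in $V$.

The groups $M_j=\Mc(\{h,\dots,\Psi^j(h)\})$ decrease and satisfy $M_{j+1}=M_0\cap\phi^mM_j\phi^{-m}$. So the sequence is constant after its first repetition. By Theorem~\ref{thm:mc}, $M_B$ is finite, and no splitting makes all of $h,\dots,\Psi^B(h)$ elliptic.

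Put $l=B+1$ and $H=\{u:ue\subseteq g^l(e)\}$. For $i<l$, the segment $g^l(e)$ contains a copy of $g^{i+1}(e)$. The latter contains $\Psi^i(b_1)g^i(e)$ and $\Psi^i(b_2)g^i(e)$, and $g^i(e)$ contains a copy of $e$. Hence $H^{-1}H$ contains a conjugate of $\Psi^i(h)$. So $e\prec g^l(e)$ by Remark~\ref{rem:prec}(2), and iterating gives $g^{lj}(e)\prec g^{l(j+1)}(e)$.

Let $V_0$ be the one-edge collapse defined by $e$. Then $g^{lj}(e)$ survives in every vertex within distance $j$ of $V_0$. The axis of $\Psi^{lj+1}(h)$ contains at least $3\ell_{V_0}(h)>0$ orbits of copies of this segment, while its translation length in $\phi^{m(lj+1)}V_0$ is $\ell_{V_0}(h)$. By Lemma~\ref{lem:surv}(3) we get $d(V_0,\phi^{m(lj+1)}V_0)>j$. Thus $\tau(\phi)\ge1/(ml)$.
\end{proof}

\section{Greedy folds and forks}

From now on $Y$ is the Cayley tree of a basis. A \emph{line} is a pair of distinct points of $\partial F$, and it has a realization in every free tree $T$. For a segment $\sigma\subset Y$ with $\sigma^\circ\ne\emptyset$, let $I_T(\sigma)$ be the intersection of the realizations in $T$ of all lines through $\sigma^\circ$. Thus $I_Y(\sigma)=\sigma^\circ$. Axes are dense among lines, so $I_T(\sigma)$ contains an edge exactly when $\sigma$ survives in $T$. Each such edge separates the boundary points behind $\sigma^\circ$ from those ahead of it. In particular, an orientation of $\sigma$ orients $I_T(\sigma)$.

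Call a segment of $T$ \emph{complete} if it contains a copy of every natural edge.

\begin{lem}\label{lem:lines}
Let $T$ be a free tree, and fix an oriented line in $Y$.
\begin{enumerate}
\item If $\sigma$ precedes $\sigma'$ on the line, without overlap, then every edge of $I_T(\sigma)$ precedes every edge of $I_T(\sigma')$.
\item If $\dep\sigma\ge d(Y,T)+2$, then $I_T(\sigma)$ contains nine non-overlapping complete segments.
\item Let $z$, $gz$, $g'z$ be distinct positively oriented subsegments of the line, starting in this order. If $z$ survives in $T$, then $\ell_T(g)<\ell_T(g')$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The tree $Y$ branches at the last point of $\sigma^\circ$. So some boundary point is ahead of $\sigma^\circ$ and behind $(\sigma')^\circ$. It is then ahead of every edge of $I_T(\sigma)$ and behind every edge of $I_T(\sigma')$.

(2) The segment $\sigma$ contains nine non-overlapping segments of depth at least $d(Y,T)$. Apply Lemma~\ref{lem:surv}(2) and part (1).

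(3) Let $e$ be an oriented edge of $I_T(z)$. The line crosses $e$, $ge$ and $g'e$ positively. The oriented axis of $g$ crosses $z$ positively, so in $T$ it crosses $e$ positively. Thus $ge$ lies $\ell_T(g)$ ahead of $e$. The same argument for $g'$ and $g'g^{-1}$ gives $\ell_T(g')=\ell_T(g)+\ell_T(g'g^{-1})$.
\end{proof}

\begin{defn}[Greedy sequence]
Let $X\to T$ be a foldable map of free trees. Subdivide to make it simplicial, and then subdivide barycentrically. The vertices have two parities, and all illegal turns occur at vertices of one parity, which we call \emph{active}. Fold every gate at every active vertex to a single edge. In the resulting tree all illegal turns occur at vertices of the other parity, which now become active. Repeat until $T$ is reached. We index the trees by the number of remaining steps, or \emph{level}:
\[
X=T_m\to\dots\to T_1\to T_0=T.
\]
\end{defn}

Legality always refers to the map to $T_0$, and lengths count subdivided edges. Each step consists of at least one and at most $6n$ folds. So $d(T_t,T_{t-1})$ is bounded, and a complete segment of $T_t$ has length greater than $t$. An active vertex of $T_t$ is not identified with any other point in $T_{t-1}$.

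\begin{lem}\label{lem:greedy}
Suppose that $\sigma\subset Y$ does not survive in $X$. Then $I_{T_t}(\sigma)$ is legal for every $t$. After removing length $2t$ from each end, it maps into $I_{T_0}(\sigma)$.
\end{lem}

\begin{proof}
Write $I_t=I_{T_t}(\sigma)$. Let $p$ be an active vertex of $T_t$, with image $\bar p$ in $T_{t-1}$. Each component of $T_t-p$ maps into a component of $T_{t-1}-\bar p$, and two of them map into the same component exactly when they are in the same gate. So a line passes through $\bar p$ if and only if it makes a legal turn at $p$.

Suppose that $I_{t-1}$ contains an illegal turn. The outer endpoints of the turn are images of active vertices $p\ne p'$ of $T_t$, and $I_t$ contains $[p,p']$. Since $p$ and $p'$ have the same image in $T_0$, this segment is not legal. By induction $I_m$ contains an illegal turn, contrary to the hypothesis.

So each $I_t$ is legal, and the active vertices in its interior map into $I_{t-1}$. We therefore lose at most two edges at each end in each step.
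\end{proof}

\begin{cor}\label{cor:shadow}
For every $c$ there is $k$ with the following property. Let $x$ be a vertex of $\CZ$, and let $\sigma\subset Y$ have depth at least $k$ and survive in no vertex within distance $2$ of $x$. Then $\sigma$ survives in every free tree $T$ such that a geodesic from $x$ to a one-edge collapse of $T$ passes within distance $c$ of $Y$.
\end{cor}

\begin{proof}
Take the greedy sequence of a foldable map $X\to T$ with $d(x,X)\le2$. By Theorem~\ref{thm:hyp}, some $d(Y,T_t)$ is bounded in terms of $c$. For large $k$, Lemma~\ref{lem:lines}(2) shows that $I_{T_t}(\sigma)$ is longer than $9t$. Apply Lemma~\ref{lem:greedy}.
\end{proof}

\begin{conv}\label{conv:XY}
For the rest of this section, $X\to Y$ is a foldable map with greedy sequence $Y_t$, and $D(t)=d(Y,Y_t)$. No constant depends on $X$ or $Y$. If $d(X,Y)\ge b$, then the least level with $D(t)\ge b$ has $D(t)$ bounded in terms of $b$. We always choose levels in this way.

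A segment of $Y$ is \emph{dead} if it does not survive in $X$. Subsegments of dead segments are dead. A \emph{$t$--edge} is the image in $Y$ of a natural edge of $Y_t$. The letters $\theta,\Theta$ denote nondecreasing functions $\mathbb N\to\mathbb N$ that exceed the identity.
\end{conv}

\begin{lem}\label{lem:complete}\
\begin{enumerate}
\item Let $\sigma$ be dead with $\dep\sigma\ge D(s)+2$. Then $\sigma$ contains the image of a legal complete segment of $Y_s$, and every legal segment of $Y_s$ mapping onto $\sigma$ is complete.
\item For every $a$ there is $a^+\ge a$ such that the following holds when $D(t)\ge a^+$. If a legal segment of $Y_t$ consists of natural edges whose images have depth at most $a$, and its image $\sigma$ is dead, then $\dep\sigma\le a^+$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemmas~\ref{lem:lines}(2) and~\ref{lem:greedy}, the middle one of nine complete segments in $I_{Y_s}(\sigma)$ is legal and maps into $\sigma$. A legal lift of $\sigma$ extends to a legal line. This line contains $I_{Y_s}(\sigma)$ and embeds in $Y$, so the lift contains the middle segment.

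(2) Choose $s$ with $D(s)\ge\Lambda(a+3n+1)$, and let $a^+$ be an upper bound for $a$ and $D(s)+2$. Then $s\le t$. Some natural edge of $Y_s$ has image of depth at least $a+3n+1$. Cut it at the images of natural vertices of $Y_t$. There are fewer than $3n$ cuts, so by~\eqref{eq:sub} some piece $J$ has image of depth greater than $a$. If the image of a natural edge of $Y_t$ overlaps a copy of $J$, it contains that copy. So the image in $Y_s$ of the given segment is not complete. Apply (1).
\end{proof}

\begin{lem}\label{lem:blocks}
For all $a_0,m,\theta$ there is $b$ with the following property. Suppose that $D(t)\ge b$. Let $\mathcal B$ be a union of at most $m$ orbits of oriented segments of $Y$ that includes all $t$--edges. Then there is $a$ with $\theta(a)\le b$ such that the following holds.

Let $\sigma=\sigma_1\sigma_2\sigma_3$ be dead and of depth at least $b$. Assume that $\dep\sigma_1\le a_0$, that $\sigma_2\in\mathcal B$, and that $\sigma_3$ lifts to a legal segment of $Y_t$ starting at a natural vertex; any of the three pieces may be absent. Then $\sigma=\mu z\nu$, where $\dep\mu\le a$ and $z$ is the shortest prefix of depth $\theta(a)$ of a member of $\mathcal B$.
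\end{lem}

\begin{proof}
Put $a_{j+1}=\theta(a_j^++2)$ and $b=a_{m+1}+2$. For some $j\le m$, no member of $\mathcal B$ has depth in $(a_j,a_{j+1}]$. Put $a=a_j^++2$. Read $\sigma_2\sigma_3$ as a sequence of members of $\mathcal B$, the last of which may be cut short. Let $\mu$ be the part of $\sigma$ before the first member of depth greater than $a_j$, or all of $\sigma$ if there is none. By Lemma~\ref{lem:complete}(2), $\mu$ consists of at most four segments of depth at most $a_j^+$. So $\dep\mu\le a$. Thus such a member exists, and its depth exceeds $\theta(a)$. Let $z$ be its shortest prefix of depth $\theta(a)$. Since $\dep(\mu z)<b$, the segment $\sigma$ contains all of $z$.
\end{proof}

\begin{defn}[Forks]
A triple $\ft=(\xi_1,\xi_2,\xi)$ of distinct points of $\partial F$ spans a tripod in $Y$. Let $R(\ft)$ be the ray from its centre to $\xi$. The triple is a \emph{$k$--fork} if the rays from the centre to $\xi_1,\xi_2,\xi$ have prefixes $\alpha_1,\alpha_2,\rho$ of depth at least $k$ such that $\bar\alpha_1\rho$ and $\bar\alpha_2\rho$ are dead. Here the bar denotes reversal.

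For a subsegment $\sigma$ of a ray, let $s(\sigma)$ be the depth of the prefix that precedes $\sigma$. Let $e(\sigma)$ be the depth of the prefix that ends with $\sigma$. We write $\ft\approx_{a,b}\ft'$ if $R(\ft)$ and $R(\ft')$ share an oriented subsegment $\sigma$ with $\dep\sigma\ge b$ and with $s(\sigma)\le a$ in both rays.
\end{defn}

\begin{lem}\label{lem:exist}
If $w\subset Y$ has depth at least $k+4$, then there is a triple with prefixes $\alpha_1,\alpha_2,\rho$ of depth at least $k$ such that each $\bar\alpha_i\rho$ lies in a copy of $w$.
\end{lem}

\begin{proof}
Take a chain $\sigma_0\prec\dots\prec\sigma_{k+4}\subseteq w$ of unions of natural edges, and orient $w$. Consider three non-overlapping copies of $\sigma_{k+3}$ in $w$. Inside the last one, choose a copy of $\sigma_{k+1}$. In that copy choose equally oriented copies $z$ and $hz$ of $\sigma_k$, with $z$ first. Both lie on the axis of $h$, and $\sigma_{k+2}$ is longer than $2\ell_Y(h)$.

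The axis contains no copy of $\sigma_{k+3}$. Indeed, suppose that it contains $g\sigma_{k+2}$ and $g'\sigma_{k+2}$. Then the axes of $h$ and of its conjugate by $g'g^{-1}$ overlap in length greater than $2\ell_Y(h)$. So these two elements commute, and $g'g^{-1}$ lies in the maximal cyclic subgroup containing $h$. Thus the axis contains no filling family of copies of $\sigma_{k+2}$.

Let $v$ be the first point of $w$ on the axis. It comes after the first copy of $\sigma_{k+3}$. Let $\bar\alpha_1$ be the part of $w$ before $v$, let $h\bar\alpha_2$ be the part before $hv$, and let $\rho$ run from $v$ to the end of $z$. At $v$, the segment $\alpha_1$ leaves the axis, while $\alpha_2$ and $\rho$ follow it in opposite directions. Extend the three segments to rays.
\end{proof}

\begin{lem}\label{lem:lift}
Let $\ft$ be a $k$--fork with $k\ge D(t)+2$. Then $Y_t$ contains a tripod with legs $\beta_1,\beta_2,\pi$, where $\pi$ is complete and each $\bar\beta_i\pi$ is legal, with the following properties.
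\begin{enumerate}
\item For $s\le t$, the images of $\beta_1$ and $\beta_2$ in $Y_s$ diverge at a natural vertex $c_s$. There is a \emph{stopping level} $u\le t$ such that their turn at $c_s$ is illegal exactly when $s>u$. In the step from $s$ to $s-1$, the divergence point advances one edge if $s>u$, and does not move otherwise.
\item If $u\le s<t$, the turn at $c_s$ determines the turn at $c_{s+1}$, independently of $\ft$.
\item The centre of $\ft$ is $c_0$. The segment from $c_0$ to the end of the image of $\pi$ is a dead prefix of $R(\ft)$.
\end{enumerate}
\end{lem}

\begin{proof}
The segments $I_{Y_t}(\alpha_1)$, $I_{Y_t}(\alpha_2)$, $I_{Y_t}(\rho)$ lie on the three legs of the tripod spanned by $\ft$ in $Y_t$. Each contains nine complete segments. Cut each leg after the seventh of these, and call the resulting legs $\beta_1,\beta_2,\pi$. Then $\bar\beta_i\pi$ lies in $I_{Y_t}(\bar\alpha_i\rho)$, at distance at least $2t$ from its ends. By Lemma~\ref{lem:greedy}, it is legal and maps into $\bar\alpha_i\rho$.

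A legal turn stays legal. If the turn at $c_{s+1}$ is illegal, its two edges are folded. The two points at distance $2$ from $c_{s+1}$ along the legs are active, so they stay distinct. Each $\beta_i$ is longer than $t$, so this proves (1). These two active points are the unique preimages of the outer endpoints of the turn at $c_s$. The turn at $c_{s+1}$ is the middle of the segment joining them. This proves (2).

Finally, $c_0$ is a branch point of $\alpha_1\cup\alpha_2\cup\rho$, so it is the centre. The direction from $c_0$ towards the image of $\pi$ lies in both segments $\bar\alpha_i\rho$, so it is the direction of $\rho$.
\end{proof}

\begin{prop}\label{prop:forks}
Put $\omega=18n^2+6n$. For all $p$ and $\theta$ there is $k$ with the following property. If $d(X,Y)\ge k$ and $\ft_1,\dots,\ft_p$ are $k$--forks, then there are $a\le k$, a set $I$ of at least $p/\omega$ indices, and elements $g_i\in F$ such that $g_i\ft_i\approx_{a,\theta(a)}g_j\ft_j$ for all $i,j\in I$.
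\end{prop}

\begin{proof}
Choose levels $0=t_0<t_1<\dots<t_{p+1}<t_*$ as follows. Let $b_j$ be the constant of Lemma~\ref{lem:blocks} for $a_0=D(t_j)+1$, $m=\omega$ and $\theta$. Require $D(t_{j+1})\ge b_j$ and $D(t_*)\ge\Lambda(b_j)$ for all $j\le p$. All these numbers are bounded in terms of $p$ and $\theta$. Take $k$ larger than their bounds by $2$.

Apply Lemma~\ref{lem:lift} at level $t_*$ to each fork. The dead prefix in part (3) contains a copy of every $t_*$--edge, so its depth is at least each $b_j$. One of the intervals $[t_j,t_{j+1})$ contains none of the $p$ stopping levels. Call it $[s,t)$.

If a fork has stopping level $u\ge t$, its dead prefix lifts to a legal segment of $Y_t$ starting at the natural vertex $c_t$. If $u<s$, cut the prefix as $\sigma_1\sigma_2\sigma_3$ at the images of $c_s$ and $c_t$. Then $\sigma_1$ has length at most $s$, so $\dep\sigma_1\le D(s)+1$ by Lemma~\ref{lem:complete}(1). The segment $\sigma_3$ lifts to a legal segment starting at $c_t$. By Lemma~\ref{lem:lift}(2), the segment $\sigma_2$ is determined, equivariantly, by an illegal turn of $Y_s$.

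There are at most $18n^2$ orbits of illegal turns in $Y_s$, and at most $6n$ orbits of oriented $t$--edges. Let $\mathcal B$ consist of the $t$--edges and the copies of the segments $\sigma_2$. Lemma~\ref{lem:blocks} gives one value of $a$, and assigns to each fork one of at most $\omega$ orbits of segments $z$. Let $I$ index a largest set of forks with the same orbit.
\end{proof}

We also need to know that the ray of a fork repeats a segment near its beginning.

\begin{prop}\label{prop:return}
For every $\theta$ there is $b$ with the following property. If $d(X,Y)\ge b$ and $\ft$ is a $b$--fork, then there are a number $a$, a subsegment $z$ of $R(\ft)$ and a finite set $H\subset F$ such that:
\begin{enumerate}
\item $s(z)\le a$ and $\dep z\ge\theta(a)$.
\item For $h\in H$, the copy $hz$ is a positively oriented subsegment of $R(\ft)$ lying after $z$, and $e(hz)\le b$.
\item The subgroup $\langle H\rangle$ is filling.
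\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:lift}, a deep dead prefix of $R(\ft)$ lifts to a legal segment of $Y_t$, provided that $D(t)$ is large and $b\ge D(t)+2$. Apply Lemma~\ref{lem:blocks} to this prefix, with a function $\Theta$ to be specified. Take for $\mathcal B$ the $t$--edges and the orbit of the initial partial $t$--edge of the prefix. We obtain a bounded $a_1$ and a dead subsegment $u$ of $R(\ft)$ that lies in a $t$--edge, with $s(u)\le a_1$ and $\dep u=\Theta(a_1)$.

Apply Lemma~\ref{lem:blocks} to $u$ in the same way, with the function $a_2\mapsto\theta(\max(a_1,a_2)+2)$, at a level $t'$ with $D(t')$ bounded in terms of $a_1$. This gives a segment $z=z^\circ\subset u$ that satisfies (1) and lies in a $t'$--edge. By Proposition~\ref{prop:fill}, there is a level $t''$, with $D(t'')$ bounded in terms of $a_1$, such that some $t''$--edge contains a filling family of copies of $z$. We choose $\Theta$ so large that the second application is valid, that $t'\le t$, and that the part of $u$ after $z$ has depth at least $D(t'')+2$. By Lemma~\ref{lem:complete}(1), that part contains a filling family of copies of $z$. If all of them are positively oriented, we are done.

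Otherwise $u$ contains copies of $z$ with both orientations. By Proposition~\ref{prop:fill}, there are edge images $w_1\prec w_2\prec w_3$, from levels with bounded $D$, such that $u\subseteq w_1$. By Lemma~\ref{lem:complete}(1), if $b$ is large then $R(\ft)$ contains a copy of $w_3$ after $u$, within a prefix of bounded depth. Let $H$ consist of all $h$ such that $hz$ lies in this copy and is positively oriented. It remains to prove (3).

Consider a filling family of copies of $w_2$ in this copy of $w_3$. Suppose first that they are equally oriented. Then one fixed copy of $z$ in $w_2$ is positively oriented in all of them, so $\langle H\rangle$ contains a filling subgroup.

Suppose instead that both orientations occur, and that $\langle H\rangle$ fixes a vertex $v$ of a splitting. Colour each copy $gz$ by $gv$. If $gz$ and $g'z$ are equally oriented in $w_2$, they are both positive in some member of the family, so $g^{-1}g'\in\langle H\rangle$ and they have the same colour. Thus $w_2$ has at most two colours, and every copy of $w_1$ in $w_2$ has all of them. So the filling subgroup given by $w_1\prec w_2$ preserves a set of one or two vertices. It then fixes a vertex, a contradiction.
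\end{proof}

\section{Proof of the main result}

For $\Phi\in\Aut(F)$ and a segment $\sigma\subset Y$, let $\Phi_\#\sigma$ be the intersection in $Y$ of the $\Phi$--images of all lines through $\sigma^\circ$. This is $I_{\Phi^{-1}Y}(\sigma)$, viewed in $Y$. So $\Phi_\#$ preserves inclusion, orientation and order, and $\Phi_\#(g\sigma)=\Phi(g)\Phi_\#\sigma$. From the definition, $(\Phi^{-1})_\#\Phi_\#\sigma\subseteq\sigma$. Also, $\sigma\subset R(\ft)$ implies $\Phi_\#\sigma\subset R(\Phi\ft)$, since $R(\ft)$ is the intersection of two lines.

\begin{lem}\label{lem:move}
Suppose that $d(Y,\Phi Y)\le r$, and put $\kappa=3r+2$.
\begin{enumerate}
\item If $\dep\sigma\ge r$, then $\dep\Phi_\#\sigma\ge\dep\sigma-r$.
\item If $\sigma\subset R(\ft)$ and $\dep\sigma\ge2r$, then $s(\Phi_\#\sigma)\le s(\sigma)+\kappa$. If, in addition, $\sigma$ is followed in $R(\ft)$ by a segment of depth $2r$, then $e(\Phi_\#\sigma)\le e(\sigma)+\kappa$.
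\item If $\ft\approx_{a,b}\ft'$ and $b\ge2r$, then $\Phi\ft\approx_{a+\kappa,\,b-\kappa}\Phi\ft'$.
\item If $\ft\approx_{a,b}\ft'\approx_{a,b}\ft''$ and $b>a+1$, then $\ft\approx_{a+1,\,b-1}\ft''$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a chain $\sigma_0\prec\dots\prec\sigma_k\subseteq\sigma$. By Lemma~\ref{lem:surv}(2), $\Phi_\#\sigma_r$ contains a natural edge. Automorphisms preserve filling subgroups, so Lemma~\ref{lem:lines}(1) gives $\Phi_\#\sigma_r\prec\dots\prec\Phi_\#\sigma_k$.

(2) Let $\sigma'\subset R(\ft)$ have depth $2r$, and let $\mu$ be the prefix of $R(\Phi\ft)$ that precedes $\Phi_\#\sigma'$. If $\dep\mu\ge r$, then $(\Phi^{-1})_\#\mu$ lies in $R(\ft)$ and precedes the nondegenerate subsegment $(\Phi^{-1})_\#\Phi_\#\sigma'$ of $\sigma'$. So (1) gives $\dep\mu\le e(\sigma')+r$. Now take for $\sigma'$ a prefix of $\sigma$, or a segment immediately after $\sigma$, and use~\eqref{eq:sub}.

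Part (3) follows from (1) and (2). For (4), intersect the two shared segments in $R(\ft')$. The intersection is obtained from one of them by removing a prefix of depth at most $a$. Apply~\eqref{eq:sub}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(1)]
Let $G$ be a torsion-free subgroup of finite index in $\Out(F)$. It suffices to show that $G$ acts acylindrically. Condition (1) of Proposition~\ref{prop:crit} is Proposition~\ref{prop:gap}. We verify condition (2), with $\omega$ as in Proposition~\ref{prop:forks}.

Fix $p,q,r,c$, and let $\phi_1,\dots,\phi_p\in G$ move $x$ and $y$ by at most $r$. Choose a Cayley tree $Y$ and a foldable map $X\to Y$ with $d(y,Y)\le2$ and $d(x,X)\le2$. We use the notation of Convention~\ref{conv:XY}.

\smallskip\noindent\emph{Constants.}
Put $r_1=2qr+4$, $\kappa=3r_1+2$ and $K=q(\kappa+1)$. Corollary~\ref{cor:shadow} gives a depth $k_1$, depending only on $c$, that works for all trees $gY$ with $g\in U(x,y,c)$. For each $a$, let $b(a)$ be the constant of Proposition~\ref{prop:return} for the function
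\[
\theta_a(a')=\max(a,a')+K+2\kappa+k_1+4 .
\]
Choose $\theta$ with $\theta(a)>b(a)+a+3K+\kappa$. Let $k$ be the constant of Proposition~\ref{prop:forks} for $p$ and $\theta$, and put $k_2=\theta(k)+r_1$. None of these depends on $x$ or $y$.

\smallskip\noindent\emph{An almost invariant ray.}
Suppose that $d(x,y)$ is large. By Corollary~\ref{cor:deep}(2) and Lemma~\ref{lem:exist}, there is a $k_2$--fork $\ft$ whose segments $\bar\alpha_j\rho$ survive in no vertex within distance $r+2$ of $x$. Lift each $\phi_i$ to $\Phi_i\in\Aut(F)$. The segment $\bar\alpha_j\rho$ does not survive in $\phi_i^{-1}X$, so $(\Phi_i)_\#(\bar\alpha_j\rho)$ is dead. It contains $(\Phi_i)_\#\alpha_j$ and $(\Phi_i)_\#\rho$, which lie on the corresponding legs of $\Phi_i\ft$. By Lemma~\ref{lem:move}(1), each $\Phi_i\ft$ is a $k$--fork.

Apply Proposition~\ref{prop:forks}, and change the lifts by inner automorphisms. We get $a\le k$ and a set $I$ of at least $p/\omega$ indices with $\Phi_i\ft\approx_{a,\theta(a)}\Phi_j\ft$ for $i,j\in I$. Let $\Psi$ be a product of at most $q$ elements $\Phi_i^{-1}\Phi_j$ with $i,j\in I$. By Lemma~\ref{lem:move}(3),(4) and induction on the number of factors,
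\begin{equation}\label{eq:fix}
\Psi\ft\approx_{a+K,\ \theta(a)-K}\ft .
\end{equation}

\smallskip\noindent\emph{The function $L$.}
Apply Proposition~\ref{prop:return} to $\ft$ and $\theta_a$, obtaining $a'$, $z$ and $H=\{h_1,\dots,h_m\}$. Define
\[
L(g)=\big(\ell_{gY}(h_1),\dots,\ell_{gY}(h_m)\big)\in\mathbb N^m,
\]
with the lexicographic order, which is a well-ordering. Let $\psi\ne1$ be a product of at most $q$ elements $\phi_i^{-1}\phi_j$ with $i,j\in I$. Then $\psi^{-1}$ has a lift $\Psi$ satisfying~\eqref{eq:fix}. Let $\sigma$ be the segment shared by $R(\ft)$ and $R(\Psi\ft)$ in~\eqref{eq:fix}, and put $\tilde z=\Psi_\#z$.

By Lemma~\ref{lem:move}(2), we have $e(\Psi(h)\tilde z)\le b(a)+\kappa<\dep\sigma$ for $h\in H$. So $z$ and the copies $hz$ end before $\sigma$ does in $R(\ft)$. Likewise, $\tilde z$ and the copies $\Psi(h)\tilde z$ end before $\sigma$ does in $R(\Psi\ft)$.

Put $A=\max(a+K,a'+\kappa)$. In their rays, each of $z,\tilde z,\sigma$ is preceded by a prefix of depth at most $A$. Both $z$ and $\tilde z$ have depth at least $A+k_1+4$. Hence $z'=z\cap\tilde z\cap\sigma$ is obtained from $z$ or from $\tilde z$ by removing at most two consecutive initial segments of depth at most $A$. By~\eqref{eq:sub}, $\dep z'\ge k_1$. Since $z'\subset\rho$, Corollary~\ref{cor:shadow} shows that $z'$ survives in $gY$ for every $g\in U(x,y,c)$.

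For $h\in H$, the copy $\Psi(h)z'$ lies in $R(\Psi\ft)$ after $z'$ and before the end of $\sigma$. Thus $hz'$ and $\Psi(h)z'$ are both positively oriented subsegments of $R(\ft)$ lying after $z'$. If $\Psi(h)\ne h$, Lemma~\ref{lem:lines}(3) shows that
\[
\ell_{\psi gY}(h)-\ell_{gY}(h)=\ell_{gY}(\Psi(h))-\ell_{gY}(h)
\]
is nonzero, with a sign independent of $g\in U(x,y,c)$.

Some $h\in H$ does satisfy $\Psi(h)\ne h$. Otherwise $\psi\in\Mc(\langle H\rangle)$. A finitely generated group of elliptic elements fixes a vertex, so this McCool group is finite by Theorem~\ref{thm:mc}(1). That is impossible, since $G$ is torsion-free. The first $h_i$ moved by $\Psi$ therefore shows that $\psi$ is monotone on $U(x,y,c)$. Proposition~\ref{prop:crit} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(2)]
For a subgroup $P$, let $Q(P)$ be the set of points of $Z$ whose $P$--orbit has diameter at most $c_1$. If $P$ is elliptic, that is, has bounded orbits, then $Q(P)\ne\emptyset$. By acylindricity, the sets $Q(P)$ with $P$ infinite have uniformly bounded diameter. In particular, the normalizer of an infinite elliptic subgroup is elliptic. A direct product of two infinite groups is also elliptic~\cite{Os}.

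We claim that $\Stab(V)$ is elliptic for every vertex $V$ of $\CZ$. For the free splitting $A\ast_{1}$, the twists form a normal subgroup $A\times A$ of the stabilizer. For $A\ast A'$ with both factors non-cyclic, they form a normal subgroup $A\times A'$. The stabilizer of $A\ast\mathbb Z$ lies in that of $A\ast_1$. This proves the claim for free splittings.

If $V$ has maximal cyclic edge group, its Dehn twist generates an infinite normal subgroup of $\Stab(V)$. The twist fixes every splitting compatible with $V$. One of these is a free splitting, so the twist is elliptic. The claim follows.

Adjacent vertices $V,V'$ have infinite common stabilizer. If one of them is cyclic, its twist shows this. If both are free, we use that a two-edge free splitting has infinite stabilizer for $n\ge3$. Both $Q(\Stab V)$ and $Q(\Stab V')$ lie in $Q(\Stab V\cap\Stab V')$. So $V\mapsto Q(\Stab V)$ is an equivariant coarsely Lipschitz map from $\CZ$ to $Z$, and the inequality follows.
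\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
The action on $\CZ$ is cobounded by Theorem~\ref{thm:hyp}(2). So (1) follows from Theorem~\ref{thm:A} and~\cite[Theorem 1.1]{GW}.

For (2), the inclusion $\CZ\to FZ_n$ is Lipschitz, and by Theorem~\ref{thm:hyp} it sends geodesics uniformly close to geodesics. Let $\phi$ be loxodromic on $FZ_n$, and let $y$ be a vertex of $\CZ$. The orbit $(\phi^iy)$ is a quasigeodesic in both graphs. Fix $r$, and suppose that $g$ moves $y$ and $\phi^My$ by at most $r$ in $FZ_n$, with $M$ large.

In $\CZ$, consider a geodesic quadrilateral with vertices $y,\phi^My,g\phi^My,gy$. The sides $[y,gy]$ and $[\phi^My,g\phi^My]$ have bounded images in $FZ_n$. So there is $i$, independent of $M$ and $g$, such that $\phi^iy$ and $\phi^{M-i}y$ are far from these two sides. They are therefore close in $\CZ$ to points $g\phi^jy$ and $g\phi^{M-j'}y$. Measuring in $FZ_n$ shows that $j$ and $j'$ are bounded independently of $M$ and $g$. Thus $g$ moves $\phi^iy$ and $\phi^{M-i}y$ in $\CZ$ by an amount bounded independently of $M$. For large $M$, Theorem~\ref{thm:A}(1) allows only finitely many such $g$. This is WPD.
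\end{proof}

\begin{rem}
The restriction to maximal cyclic edge groups enters the proof of acylindricity through Theorem~\ref{thm:mc}(1), since the twist of a splitting over a non-maximal cyclic group can be trivial. For the graph $FZ_n$ we claim only WPD, and not acylindricity.
\end{rem}

\end{document}
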